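\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bJ}{{\bf J}}
\newcommand{\bD}{{\bf D}}
\newcommand{\bg}{{\bf g}}
\newcommand{\bh}{{\bf h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
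\newcommand{\oX}{\mathring{\mathcal{X}}}
\newcommand{\oY}{\mathring{\mathcal{Y}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Lie}{\mathfrak{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Specifying charges at the critical decay rate]
{Specifying angular momentum and center of mass at the critical decay rate, and the rigidity of stationary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider asymptotically flat vacuum initial data with future timelike energy-momentum, in any dimension $n\ge3$ and with no parity condition. We show that the angular momentum and center of mass can be changed by arbitrary amounts, with the energy-momentum fixed, by a perturbation which is arbitrarily small at the decay rate $(n-1)/2$. This rate is optimal. The perturbation can be made to vanish on any given compact set if and only if the end is not stationary. In that case one can also attach any vacuum end of the same mass, which is the borderline case of obstruction-free gluing. For stationary ends the obstruction is a local positive mass theorem, which we prove together with its equality case.
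\end{abstract}

\maketitle

\section{Introduction}
An asymptotically flat solution of the Einstein equations has one conserved quantity for each generator of the Poincar\'e group: the energy $E$, linear momentum $\bP$, angular momentum $\bJ$, and center of mass $\bC$. The positive mass theorem restricts the first two. Huang, Schoen, and Wang \cite{HSW} proved that in dimension three the last two are free. Nontrivial vacuum data which decay like $|x|^{-1}$ and satisfy the Regge--Teitelboim parity condition can be perturbed to have any $\bJ$ and $\bC$ and the same $(E,\bP)$. Their perturbation is not localized, and it is small in $W^{2,p}_{-q}\times W^{1,p}_{-1-q}$ for $q<1$.

Localized perturbations come from gluing. Corvino \cite{C}, Corvino--Schoen \cite{CS}, and Chru\'sciel--Delay \cite{CD} attach a Schwarzschild or Kerr end whose parameters are determined by the construction. Czimek and Rodnianski \cite{CR} discovered that the parameters can be chosen if enough energy is added. Mao, Oh, and Tao \cite{MOT} then showed, in dimension three, that any vacuum end with $E'-E>|\bP'-\bP|$ can be attached. The strict inequality excludes the situation of \cite{HSW}, in which the energy-momentum does not change.

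In this paper we determine how small the perturbation in \cite{HSW} can be, and when it can be localized near infinity. We reach the endpoint $q=1$, and its analogue $q=(n-1)/2$ in all dimensions, with no parity condition. Beyond the endpoint the statement is false. Localization is possible exactly when the end is not stationary.

The idea is that a wave of amplitude $R^{-(n-1)/2}$ in a shell of radius $R$ carries angular momentum of order one and energy of order $R^{-1}$. Since the effect is quadratic, sharing it among many shells makes the amplitude small even at the critical rate. The energy of the waves has to be taken from the given data, and the far region can supply it unless it is stationary.

Let $n\ge3$, and let $M$ be the union of a compact set, possibly with boundary, and an end with fixed coordinates $\{x^i\}$. Write $r=|x|$ and $A=\{1<r<2\}$. Initial data $(g,\pi)$ are smooth, and $\pi=K-(\tr_gK)g$. We fix
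\[
k\ge2,\qquad n<p<\infty,\qquad \frac{n-2}{2}<q<q_*:=\frac{n-1}{2}.
\]
For a pair $v=(h,w)$ of symmetric tensors put
\[
v^\rho(x)=(h(\rho x),\rho\, w(\rho x)),\qquad
\|v\|_\beta=\sup_\rho\rho^\beta\|v^\rho\|_{W^{k,p}(A)\times W^{k-1,p}(A)}.
\]
The supremum is over the shells $\rho A$ in the domain, and on $M$ we add the Sobolev norm over a compact core. Denote the resulting space by $\cX_\beta$. We also use the spaces $W^{k,p}_{-\beta}$, with norm $(\sum_{j\le k}\int|r^{\beta+j}\partial^jf|^pr^{-n}dx)^{1/p}$ in the end.

We call $(g,\pi)$ \emph{asymptotically flat} if $u=(g-\delta,\pi)\in\cX_q$ in the end. Faster decay is allowed, so the data of \cite{HSW} are included, with $k=2$. For a lapse-shift pair $\xi=(N,X)$ let
\[
Q_\rho(v;\xi)=\int_{r=\rho}\left[N(h_{ij,i}-h_{ii,j})-N_{,i}h_{ij}+N_{,j}h_{ii}+2X^iw_{ij}\right]\frac{x^j}{r}\,d\sigma_0,
\]
and let $Q_\infty$ be the limit as $\rho\to\infty$. With $c_n=2(n-1)|S^{n-1}|$, the numbers $c_nE$, $c_n\bP_i$, $c_nE\bC^i$, $c_nE\bJ_{ij}$ are the values of $Q_\infty(u;\xi)$ for
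\begin{equation}\label{eq:basis}
\xi=(1,0),\quad(0,\partial_i),\quad(x^i,0),\quad(0,x^i\partial_j-x^j\partial_i).
\end{equation}
The mass is $m=(E^2-|\bP|^2)^{1/2}$. For the nontrivial complete data of \cite{HSW}, our hypothesis $E>|\bP|$ holds by the positive mass theorem.

Without a parity condition, $\bC$ and $\bJ$ need not exist, and they can be altered by a change of slicing \cite{CHWY}. We therefore compare them only for vacuum data with $\bar u-u\in\cX_{n-1}$. Then $Q_\infty(\bar u-u;\xi)$ exists, and it defines $\overline\bC-\bC$ and $\overline\bJ-\bJ$. These are the actual differences whenever $\bC$ and $\bJ$ exist.

\begin{THM}\label{thm:critical}
Let $(M,g,\pi)$ be an asymptotically flat vacuum initial data set with $E>|\bP|$. Given a skew-symmetric matrix $\alpha$, a vector $\vec\gamma\in\R^n$, and $\epsilon>0$, there are vacuum data $(\bar g,\bar\pi)$ on $M$ with $(\bar g-g,\bar\pi-\pi)\in\cX_{n-1}$,
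\begin{equation}\label{eq:small}
\|\bar g-g\|_{W^{k,p}_{-q_*}}+\|\bar\pi-\pi\|_{W^{k-1,p}_{-1-q_*}}\le\epsilon,
\end{equation}
and
\[
\overline E=E,\qquad\overline\bP=\bP,\qquad\overline\bJ-\bJ=\alpha,\qquad\overline\bC-\bC=\vec\gamma.
\]
If $(g-\delta,\pi)\in\cX_{q_*}$ and $(\alpha,\vec\gamma)\ne0$, the weight $q_*$ in \eqref{eq:small} cannot be increased.
\end{THM}

In dimension three this gives $|\bar g-g|\le C\epsilon r^{-1}$ and $|\bar\pi-\pi|\le C\epsilon r^{-2}$, and the optimality statement applies to all the data considered in \cite{HSW}.

Let $\Phi$ be the constraint map. We call the end \emph{stationary} if the Killing initial data equation $D\Phi_u^*\xi=0$ has a solution near infinity which tends to a nonzero constant vector. As we recall in Section \ref{sec:rigid}, this vector is timelike under the hypotheses of Theorem \ref{thm:rigid}.

\begin{THM}\label{thm:local}
Let $(M,g,\pi)$ be as in Theorem \ref{thm:critical}, and suppose that the end is not stationary. Let $M_0\subset M$ be compact.
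\begin{enumerate}
\item[(i)] The data in Theorem \ref{thm:critical} can be chosen equal to $(g,\pi)$ on $M_0$.
\item[(ii)] Let $(g',\pi')$ be any asymptotically flat vacuum end with $E'>|\bP'|$ and $m'\ge m$. There are vacuum data on $M$ which equal $(g,\pi)$ on $M_0$ and $(g',\pi')$ near infinity. If $(E',\bP')=(E,\bP)$ and $\beta<q$, they can be chosen arbitrarily close to $(g,\pi)$ in $\cX_\beta$.
\end{enumerate}
\end{THM}

For example, when $n=3$ one may attach any boosted Kerr end with exactly the original energy-momentum.

For the converse, we call the components of $Q_\infty$ along the Lorentz generators which fix the energy-momentum the \emph{intrinsic angular momentum}. When $\bP=0$ this is $c_nE\bJ$.

\begin{THM}\label{thm:rigid}
Let $u=(g-\delta,\pi)$ be a stationary vacuum end with $E>|\bP|$, such that $\partial^j(g-\delta)=O(r^{-q-j})$ and $\partial^j\pi=O(r^{-q-1-j})$ for all $j\ge0$. For every $B>0$ there are $R_0$ and $C$ with the following property. Suppose that $\bar u$ satisfies the dominant energy condition, that $\Phi(\bar u)$ is integrable, and that
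\[
\|\bar u-u\|_q\le B,\qquad\bar u=u\ \text{ for }r\le R,\qquad R\ge R_0.
\]
\begin{enumerate}
\item[(i)] Then $\overline E>|\overline\bP|$ and $\overline m\ge m$. If $\overline m=m$, then $\bar u$ is induced, for $r>R/2$, on a spacelike hypersurface in the stationary development of $u$.
\item[(ii)] If $\bar u$ is vacuum and $\bar u-u\in\cX_{n-1}$, the change of the intrinsic angular momentum is at most $CR^{-q}$.
\end{enumerate}
\end{THM}

Part (i) is a local converse to the principle that mass minimizers are stationary \cite{C,Ba,HH}. It uses the positivity of the second variation of the mass at flat space, due to Brill--Deser \cite{BD} and Choquet-Bruhat--Marsden \cite{CBM}. An and Huang \cite{AH} recently proved local minimality of strictly stable static metrics among time-symmetric extensions, with Bartnik boundary conditions. Theorem \ref{thm:rigid} allows rotating backgrounds such as Kerr, and competitors which are not time-symmetric. Because of the bound $B$ it is also a local result, and it does not compute the Bartnik mass.

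Several of our tools are borrowed. Transverse-traceless tensors with prescribed quadratic moments appear in \cite{HSW}, high frequency waves in \cite{CR}, and disjoint bumps and Bogovski\u\i{} operators in \cite{MOT}. The removal of the cokernel by a topological argument goes back to \cite{C,CS}.

In Section \ref{sec:linear} we construct the waves, and in Section \ref{sec:lower} we lower the energy of the given data. Section \ref{sec:specify} contains the proofs of Theorems \ref{thm:critical} and \ref{thm:local}, and Section \ref{sec:rigid} that of Theorem \ref{thm:rigid}.

\section{Linearized solutions with prescribed moments}\label{sec:linear}
From now on we represent $\pi$ in the end by the density $\pi^{ij}\sqrt{\det g}$. This changes $u$ by an element of $\cX_{2q}$, and a difference in $\cX_\beta$ by an element of $\cX_{\beta+q}$, so it does not affect the theorems. The constraint map $\Phi=(\Phi_0,\Phi_i)$ is
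\[
\Phi_0=\sqrt{\det g}\,R_g+\frac{\frac1{n-1}(\tr_g\pi)^2-|\pi|_g^2}{\sqrt{\det g}},\qquad
\Phi_i=2(g_{ij}\pi^{jl})_{,l}-\pi^{jl}g_{jl,i}.
\]
The dominant energy condition reads $\Phi_0\ge|(\Phi_i)|_g$. For $u=(h,w)$ put $\bD u=(\partial h,w)$. Then $\Phi(u)=Lu+\cN(u)$, where
\begin{align}
Lu&=(h_{ij,ij}-h_{ii,jj},\ 2w_{ij,j}),\notag\\
\cN(u)&=\partial\big(\cA(h)\bD u\big)+\cA'(h)(\bD u,\bD u).\label{eq:structure}
\end{align}
The first term in \eqref{eq:structure} is a divergence, $\cA$ and $\cA'$ are smooth functions of $h$, and $\cA(0)=0$.

Let $\cY_\beta$ be the space with norm $\|f\|'_\beta=\sup_\rho\rho^{\beta+2}\|f(\rho\,\cdot)\|_{W^{k-2,p}(A)}$. Since $p>n$, the map $\cN$ is smooth on each rescaled shell. For $U,y$ small in $\cX_0$ and $\beta'\ge0$ we have
\begin{equation}\label{eq:quad}
\|\cN(U+y)-\cN(U)\|'_{\beta+\beta'}\le C(\|U\|_{\beta'}+\|y\|_{\beta'})\|y\|_\beta.
\end{equation}

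The pairs \eqref{eq:basis} span $\fp=\ker L^*$. We write $\fp=\ft\oplus\fl$ for its splitting into constant and linear pairs, and $d=\dim\fp$. For $\xi\in\fp$, the vector field whose flux is $Q_\rho(v;\xi)$ has divergence $\xi\cdot Lv$. Let $\PP(u)=c_n(E,\bP)\in\ft^*$. If $u,u'$ are vacuum and lie in a bounded set of $\cX_q$, and $y=u'-u$, then \eqref{eq:quad} gives, for large $\rho$,
\begin{equation}\label{eq:flux}
\begin{aligned}
\big|Q_\rho(y)|_{\ft}-(\PP(u')-\PP(u))\big|&\le C\|y\|_q\,\rho^{n-2-2q},\\
\big|Q_\rho(y)|_{\fl}\big|&\le C\|y\|_q\,\rho^{n-1-2q}.
\end{aligned}
\end{equation}
The scaling $u\mapsto u^R$ preserves the vacuum equations, and
\begin{equation}\label{eq:scale}
Q_\rho(v^R)=\big(R^{2-n}Q_{R\rho}(v)|_{\ft},\ R^{1-n}Q_{R\rho}(v)|_{\fl}\big).
\end{equation}

Let $\cN_2$ be the quadratic part of $\cN$. For compactly supported $v$ define $\cB(v)\in\fp^*$ by
\[
\cB(v;\xi)=-\int\xi\cdot\cN_2(v)\,dx.
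\]
A \emph{wave} is a pair $v=(\sigma,\tau)$ of smooth, compactly supported, trace-free and divergence-free symmetric tensors. Waves satisfy $Lv=0$.

\begin{lemma}\label{lem:B}
For a wave $v=(\sigma,\tau)$ and $\xi=(N,X)\in\fp$,
\[
\cB(v;\xi)=\int\Big[N\big(\tfrac14|\partial\sigma|^2+|\tau|^2\big)+\tau\cdot\Lie_X\sigma\Big]dx.
\]
\end{lemma}
\begin{proof}
The quadratic part of $\Phi_0$ is $\sigma\cdot\Delta\sigma+\frac34|\partial\sigma|^2-\frac12\sigma_{ij,l}\sigma_{il,j}-|\tau|^2$. We have $\sigma\cdot\Delta\sigma=\frac12\Delta|\sigma|^2-|\partial\sigma|^2$ and $\sigma_{ij,l}\sigma_{il,j}=(\sigma_{ij}\sigma_{il})_{,jl}$, and second derivatives integrate to zero against the affine function $N$. Finally $\int X^i\Phi_i=-\int\tau\cdot\Lie_X(\delta+\sigma)$ and $\Lie_X\delta=0$.
\end{proof}

For $x\in A$ and a unit vector $e$, define $\ell_{x,e}\in\fp^*$ by $\ell_{x,e}(\xi)=N(x)+X(x)\cdot e$. These are the charges of a massless particle at $x$. Let $\mathcal C$ be the convex cone which they generate.

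\begin{lemma}\label{lem:packet}
Let $\varphi\in C_0^\infty(A)$ with $\int\varphi^2=1$. There are waves $v$ supported in $\operatorname{supp}\varphi$ with $\cB(v)$ arbitrarily close to $\int\varphi^2\ell_{x,e}\,dx$.
\end{lemma}
\begin{proof}
The Fourier symbol of the transverse-traceless projection is
\[
H\mapsto P_\kappa HP_\kappa-\tfrac1{n-1}\tr(P_\kappa H)P_\kappa,\qquad P_\kappa=I-|\kappa|^{-2}\kappa\otimes\kappa.
\]
Multiplied by $|\kappa|^4$, it is the symbol of a differential operator $\mathcal T$ with trace-free and divergence-free values. As $n\ge3$, there is a trace-free symmetric matrix $H$ with $He=0$ and $|H|=1$. Put
\[
\sigma=2\nu^{-5}\mathcal T\big(\varphi\cos(\nu e\cdot x)H\big),\qquad\tau=\tfrac12\partial_e\sigma.
\]
As $\nu\to\infty$ we have $\sigma=O(\nu^{-1})$ and $\partial_i\sigma=-2e_i\varphi\sin(\nu e\cdot x)H+O(\nu^{-1})$. The integrand in Lemma \ref{lem:B} is thus $2\varphi^2\sin^2(\nu e\cdot x)(N+X\cdot e)+O(\nu^{-1})$, and the claim follows.
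\end{proof}

\begin{lemma}\label{lem:cone}
If $b\in\ft^*$ is future timelike, that is, $b_0>|\vec b|$, then $(b,0)$ is an interior point of $\mathcal C$.
\end{lemma}
\begin{proof}
Otherwise some nonzero $\xi=(N,X)\in\fp$ is nonnegative on $\mathcal C$ and has $b(\xi(0))\le0$. Then $N\ge|X|$ on $A$, and by convexity on $\{r<2\}$. Since $b$ is future timelike, $\xi(0)=0$. Now $N$ is linear and nonnegative near $0$, so $N=0$ and $X=0$, a contradiction.
\end{proof}

The linear interaction of a wave with the background can be much larger than $\cB$. To remove it we will impose $d$ linear conditions, which are not known in advance. Denote by $\|\cdot\|_*$ the norm in \eqref{eq:small}. We say that a finite-dimensional space $\cW$ of waves \emph{realizes $z_0\in\fp^*$ with bound $\epsilon$} if there is a closed ball $\cU$ centered at $z_0$ with the following property: for every subspace $\cW'\subset\cW$ of codimension at most $d$, there is a continuous map $v:\cU\to\cW'$ with
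\[
\cB(v(z))=z,\qquad\|v(z)\|_*\le\epsilon.
\]

\begin{thm}\label{thm:waves}
Let $b\in\ft^*$ be future timelike.
\begin{enumerate}
\item[(i)] Some space of waves supported in $A$ realizes $(b,0)$ with a finite bound.
\item[(ii)] Given $\omega\in\fl^*$ and $\epsilon>0$, there are $\lambda>0$ and a space of waves supported in $\{r>1\}$ which realizes $(\lambda b,\omega)$ with bound $\epsilon$.
\end{enumerate}
\end{thm}
\begin{proof}
We first realize an arbitrary interior point $z_0$ of $\mathcal C$, which proves (i). Write $z_0=\sum_is_i\ell_i$, where the $s_i$ are positive and the finitely many $\ell_i=\ell_{x_i,e_i}$ span $\fp^*$. This is possible because $z_0$ remains in $\mathcal C$ after we subtract a small multiple of the sum of a spanning family. By linear algebra there is $\delta_0>0$ such that, whenever $|\ell_i'-\ell_i|\le\delta_0$ for all $i$, we can write $z=\sum_is_i(z)\ell_i'$ on $\cU=\{|z-z_0|\le\delta_0\}$, with $s_i(z)\in[s_i/2,2s_i]$ affine in $z$.

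By Lemma \ref{lem:packet}, choose waves $v_{ij}$, $0\le j\le d$, with pairwise disjoint supports in $A$ and $|\cB(v_{ij})-\ell_i|\le\delta_0$. Let $\cW$ be their span. Given $\cW'$, for each $i$ there is $v_i=\sum_jc_{ij}v_{ij}\in\cW'$ with $\sum_jc_{ij}^2=1$. Then $\ell_i'=\cB(v_i)=\sum_jc_{ij}^2\cB(v_{ij})$ is within $\delta_0$ of $\ell_i$. The map $v(z)=\sum_i\sqrt{s_i(z)}\,v_i$ satisfies $\cB(v(z))=z$, and it is bounded independently of $\cW'$.

For (ii), Lemma \ref{lem:cone} shows that $(\lambda_0b,\omega)$ is interior to $\mathcal C$ for large $\lambda_0$. Let $\cW$ realize it as above, and consider the injective linear map on $\cW$ given by
\[
\Sigma_lv=l^{-1/2}\sum_{j=0}^{l-1}2^{-jq_*}\,v^{2^{-j}}.
\]
The summands have disjoint supports. By scaling, $\|\Sigma_lv\|_*=l^{1/p-1/2}\|v\|_*$ and
\[
\cB(\Sigma_lv)=\big(\lambda_l\,\cB(v)|_{\ft},\ \cB(v)|_{\fl}\big),\qquad\lambda_l=l^{-1}\sum_{j=0}^{l-1}2^{-j}.
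\]
Since $p>2$, for large $l$ the space $\Sigma_l\cW$ realizes $(\lambda_l\lambda_0b,\omega)$ with bound $\epsilon$.
\end{proof}

\section{Lowering the energy}\label{sec:lower}
We first set up the correction of approximate solutions. We work on $\{r>1/2\}$, and denote by $\oX_\beta$ and $\oY_\beta$ the subspaces of elements supported in a closed set $\Omega$. There are three cases:
\begin{enumerate}
\item[(a)] $\Omega=\{r\ge1\}$ and $\beta=q$, so that $\beta<n-2$;
\item[(b)] $\Omega=\{r\ge1\}$ and $\beta=n-1+q$;
\item[(c)] $\Omega=\Omega_0:=\{1\le r\le4\}$ and $\beta=0$.
\end{enumerate}
Let $\xi_1,\dots,\xi_d$ be the basis \eqref{eq:basis}, with $\xi_I$ of degree $d_I\in\{0,1\}$. Choose $\phi^I\in C_0^\infty(A;\R^{1+n})$ dual to this basis for the $L^2$ pairing $\langle\cdot,\cdot\rangle$. Operators like the following one are constructed in \cite{MOT,IMOT}.

\begin{lemma}\label{lem:S}
There is a bounded linear map $S:\oY_\beta\to\oX_\beta$ with $LSf=f$ in case \textup{(a)}, and $LSf=f-\sum_I\langle f,\xi_I\rangle\phi^I$ in cases \textup{(b)} and \textup{(c)}. Locally, $\partial\bD Sf$ is the sum of a smooth function and $Tf$, where $T$ is a pseudodifferential operator of order zero whose $L^p$ norm is bounded uniformly over the shells $\rho A$.
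\end{lemma}
\begin{proof}
We use Bogovski\u\i's operators $B_i$; see \cite{CMc}. They are pseudodifferential operators of order $-1$ on $\R^n$ which preserve support in $\Omega_0$, and $\partial_iB_if=f$ whenever $f$ is supported in $\Omega_0$ and $\int f=0$.

Let $f=(f_0,f_i)$ be supported in $\Omega_0$ and orthogonal to $\fp$. Then $\int B_if_0=-\int x^if_0=0$. Hence $H_{ij}=\frac12(B_iB_j+B_jB_i)f_0$ satisfies $H_{ij,ij}=f_0$, and we put $h=H-\frac{\tr H}{n-1}\delta$. Likewise, the skew part $V_{[ij]}$ of $V_{ij}=B_jf_i$ has integral zero. We put
\[
G_{ijl}=B_lV_{[ij]},\qquad2w_{ij}=V_{(ij)}+\partial_l(G_{ilj}+G_{jli}).
\]
Then $2w_{ij,j}=V_{(ij),j}+V_{[il],l}=f_i$. So $S_0f=(h,w)$ solves $LS_0f=f$ and is supported in $\Omega_0$. In case (c), apply $S_0$ to $f-\sum\langle f,\xi_I\rangle\phi^I$.

In the other cases, let $S_j$ be $S_0$ rescaled to $2^j\Omega_0$. Let $\psi_j$, $j\ge0$, be a dyadic partition of unity on $\Omega$ with $\Omega\cap\operatorname{supp}\psi_j\subset2^j\Omega_0$, and let $\phi^I_j=2^{-j(n+d_I)}\phi^I(2^{-j}\cdot)$. Put
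\[
M_{I,j}=\sum_{i<j}\langle\psi_if,\xi_I\rangle\ \text{ in case (a)},\qquad
M_{I,j}=-\sum_{i\ge j}\langle\psi_if,\xi_I\rangle\ \text{ in case (b)}.
\]
Summing a geometric series gives $|M_{I,j}|\le C2^{j(n-2+d_I-\beta)}\|f\|'_\beta$ in both cases. The function
\[
\tilde f_j=\psi_jf+\sum_I\big(M_{I,j}\phi^I_j-M_{I,j+1}\phi^I_{j+1}\big)
\]
is supported in $2^j\Omega_0$, is orthogonal to $\fp$, and has $\|\tilde f_j\|'_\beta\le C\|f\|'_\beta$. Since $\sum_j\tilde f_j=f+\sum_IM_{I,0}\phi^I$, we may take $Sf=\sum_jS_j\tilde f_j$.
\end{proof}

\begin{prop}\label{prop:solve}
For sufficiently small $(U,e,v)\in\cX_0\times\oY_\beta\times\oX_\beta$, the equation
\begin{equation}\label{eq:fixed}
f=-e-\cN(U+v+Sf)+\cN(U)
\end{equation}
has a unique small solution $f\in\oY_\beta$. It depends smoothly on $(U,e,v)$, and
\begin{equation}\label{eq:fest}
\|f+e\|'_\beta\le C\big(\|U\|_0+\|e\|'_\beta+\|v\|_\beta\big)\big(\|e\|'_\beta+\|v\|_\beta\big).
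\end{equation}
If $U,e,v$ are smooth, so is $Sf$. If $e=\Phi(U)$ and $Lv=0$, then $\Phi(U+v+Sf)=LSf-f$.
\end{prop}
\begin{proof}
By \eqref{eq:quad}, the right side of \eqref{eq:fixed} is a contraction on a small ball of $\oY_\beta$, and it is smooth in all variables. This gives existence, smooth dependence, and \eqref{eq:fest}. The last identity follows by substitution.

For regularity, write \eqref{eq:fixed} locally as $f+\cA\,Tf=G$. Here $\cA$ is evaluated at the metric part of $U+v+Sf$, so it is uniformly small, and $G$ is a smooth function of $x$, $Sf$, and $\bD Sf$. If $f\in W^{j,p}_{\rm loc}$, then $G\in W^{j+1,p}_{\rm loc}$ and $\cA\in C^{j+1}$, because $p>n$. For cutoffs $\varphi,\tilde\varphi$ in a shell with $\tilde\varphi\varphi=\varphi$, the commutator $[T,\varphi]$ has order $-1$. Hence
\[
(I+\tilde\varphi\cA T\tilde\varphi)(\varphi f)\in W^{j+1,p}.
\]
Differentiate $j$ times and take a difference quotient. The commutator terms are bounded in $L^p$ in terms of $\|\varphi f\|_{W^{j,p}}$, and $\tilde\varphi\cA T\tilde\varphi$ has norm at most $1/2$ on $L^p$. Thus $\varphi f\in W^{j+1,p}$, and we conclude by induction.
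\end{proof}

We also recall the prolongation of the Killing initial data equations. The equation $D\Phi_u^*\xi=0$ consists of $\Lie_Xg+2NK=0$ and an equation for the Hessian of $N$. Differentiating the first of these gives
\begin{equation}\label{eq:prolong}
\partial^2\xi=\cA_1(u)\,\partial\xi+\cA_2(u)\,\xi.
\end{equation}
Here $\cA_1$ is linear in $\bD u$, $\cA_2$ is linear in $\partial\bD u$ and $\bD u\otimes\bD u$, and the coefficients are smooth functions of $h$.

\begin{prop}\label{prop:lower}
Let $u$ be asymptotically flat vacuum data on $M$ with $E>|\bP|$. There are a future timelike $b\in\ft^*$ and vacuum data $u_s$ on $M$, for small $s\ge0$, with
\[
\|u_s-u\|_q\le Cs,\qquad\PP(u_s)=\PP(u)-sb+o(s).
\]
If the end is not stationary, we can take $u_s=u$ on any given compact set.
\end{prop}
\begin{proof}
In general we use scaling, with a cutoff which avoids the loss of a derivative at infinity. Let $\phi_\lambda$ be a smooth family of diffeomorphisms of $M$ with $\phi_1=\mathrm{id}$ and $\phi_\lambda(x)=\lambda x$ for large $r$. The vacuum data $(\lambda^{-2}\phi_\lambda^*g,\lambda^{-1}\phi_\lambda^*K)$ extend $u^\lambda$ to $M$, and $\PP(u^\lambda)=\lambda^{2-n}\PP(u)$. Let $\dot u$ be the derivative of $u^\lambda$ at $\lambda=1$.

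Fix a cutoff $\chi$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. For large $\rho$ put $\chi_\rho=\chi(\cdot/\rho)$ and $U_s=u+\chi_\rho(u^{1+s}-u)$. Then $\Phi(U_s)$ is supported in $\rho\overline A$, and its derivative at $s=0$ is $[D\Phi_u,\chi_\rho]\dot u$. This involves only $\dot u$ and $\bD\dot u$, so it is bounded in $\cY_q$ uniformly in $\rho$. Proposition \ref{prop:solve}, in case (a) and at scale $\rho$, gives a smooth curve of vacuum data $u_s=U_s+y_s$ in $\cX_q$. The correction $y_s$ is supported in $\{r\ge\rho\}$, and $\|y_s\|_q\le Cs$ for $s\le s_0(\rho)$, with $C$ independent of $\rho$.

The difference $u_s-u^{1+s}=(1-\chi_\rho)(u-u^{1+s})+y_s$ vanishes for $r\le\rho$. Its norm $\|\cdot\|_q$, taken with $k=1$, is at most $Cs$. The divergence term in \eqref{eq:structure} has no flux at infinity, so
\[
|\PP(u_s)-\PP(u^{1+s})|=\Big|\int_{r\ge\rho}\big(\cN(u_s)-\cN(u^{1+s})\big)dx\Big|\le Cs\rho^{n-2-2q}.
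\]
Thus $b=-\partial_s\PP(u_s)|_{s=0}$ is within $C\rho^{n-2-2q}$ of $(n-2)\PP(u)$. It is future timelike when $\rho$ is large.

The second assertion is a Lagrange multiplier argument in the spirit of \cite{Ba}. Rescale so that the compact set lies inside the sphere $r=1$ and $u$ is small on $\{r>1/2\}$. For $v\in C_0^\infty(\{r>1\})$, apply case (a) of Proposition \ref{prop:solve} to $(u+sv,\Phi(u+sv),0)$. We obtain vacuum data $u_s=u+sv+Sf_s$, unchanged for $r\le1$. With $\mathcal M=D\cN_u$, the derivative of $f_s$ at $s=0$ is $\dot f=-(I+\mathcal MS)^{-1}D\Phi_uv$. So for $a\in\ft$,
\[
\partial_s\PP(u_s)(a)\big|_{s=0}=-\int a\cdot\mathcal M(v+S\dot f)\,dx=-\langle a+\eta,D\Phi_uv\rangle,
\]
where the distribution $\eta$ is defined by $\langle\eta,f\rangle=-\int a\cdot\mathcal MS(I+\mathcal MS)^{-1}f\,dx$. Since $\mathcal M$ maps $\cX_q$ into $\cY_{2q}\subset L^1$, we have $|\langle\eta,f\rangle|\le C\|f\|'_q$.

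It suffices to show that the linear map $v\mapsto\partial_s\PP(u_s)|_{s=0}$ is onto $\ft^*$. If it is not, then for some $a\ne0$ the distribution $\xi=a+\eta$ solves $D\Phi_u^*\xi=0$ on $\{r>1\}$. By \eqref{eq:prolong} it is smooth. Put $\xi_\rho=\xi(\rho\,\cdot)$. For each test function $\phi$ on $A$ we have $\langle\xi_\rho-a,\phi\rangle=O(\rho^{q+2-n})\to0$. The Poincar\'e inequality and \eqref{eq:prolong} then give
\[
\|\xi_\rho-a\|_{W^{2,p}(A)}\le C\|\partial^2\xi_\rho\|_{L^p(A)}+o(1)\le C\rho^{-q}\|\xi_\rho\|_{W^{2,p}(A)}+o(1).
\]
Hence $\xi\to a$ at infinity, and the end is stationary.
\end{proof}

\section{Specifying the charges and the end}\label{sec:specify}
Both existence theorems follow from the next statement, in which $t$ is the amplitude of the wave. The background $U$ is allowed to be much larger than $t$.

\begin{prop}\label{prop:glue}
In case \textup{(b)} or \textup{(c)}, let $\cW$ be a space of waves supported in $\Omega$ which realizes $z_0$ with bound $\epsilon$. Let $t>0$ and the smooth pair $U$ depend on a parameter $R$, with $e=\Phi(U)\in\oY_\beta$. Suppose that, as $R\to\infty$,
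\[
t+\|U\|_0\to0,\qquad\|e\|'_\beta=o(t),\qquad\|U\|_0\|e\|'_\beta=o(t^2),\qquad t^{-2}\langle e,\cdot\rangle\to z_0\ \text{ in }\fp^*.
\]
Then for large $R$ there are $v\in\cW$ with $\|v\|_*\le\epsilon$ and a smooth $v'\in\oX_\beta$ with $\|v'\|_\beta=o(t)$ such that $\Phi(U+tv+v')=0$.
\end{prop}
\begin{proof}
For $v\in\cW$ let $f(U,e,v)$ solve \eqref{eq:fixed}, and put $\cF(U,e,v)=-\langle f,\cdot\rangle\in\fp^*$. We need a zero of $\cF$. This is a smooth function of three independent variables near the origin. By \eqref{eq:fixed}, $\cF(0,0,v)=-\cB(v)+O(|v|^3)$. By \eqref{eq:fest} and the hypotheses, $\cF(U,e,0)=t^2z_0+o(t^2)$. Taylor's formula in $v$ and the continuity of the second derivative at the origin give
\[
\cF(U,e,tv)=t^2z_0+t\,\partial_v\cF(U,e,0)v-t^2\cB(v)+o(t^2),
\]
uniformly for $\|v\|_*\le\epsilon$.

The kernel $\cW'$ of $\partial_v\cF(U,e,0)$ has codimension at most $d$. Let $v:\cU\to\cW'$ be the corresponding map. Then
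\[
z\mapsto z+t^{-2}\cF(U,e,tv(z))
\]
is continuous and equals $z_0+o(1)$ uniformly on $\cU$. For large $R$ it has a fixed point $z$ by Brouwer's theorem. Take $v=v(z)$ and $v'=Sf(U,e,tv)$. The bound on $v'$ follows from \eqref{eq:fest}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:critical} and \ref{thm:local}\textup{(i)}]
Let $\omega\in\fl^*$ have components $c_nE(\vec\gamma,\alpha)$. We first choose a tail which carries this charge. For a function $\varphi$ and a vector field $W$,
\[
L\Big(-\frac{\varphi}{n-1}\delta,\ \frac12\big(\Lie_W\delta-(\Div W)\delta\big)\Big)=(\Delta\varphi,\Delta W).
\]
There is a combination of first derivatives of the Dirac mass which acts on $\fp$ as $(0,\omega)$. Let $(\varphi,W)$ be its Newtonian potential. The resulting pair $v_\omega$ satisfies $Lv_\omega=0$ for $r>0$, $Q_\rho(v_\omega)=(0,\omega)$, and $v_\omega^R=R^{1-n}v_\omega$.

Take $u_s$ and $b$ from Proposition \ref{prop:lower}. By Theorem \ref{thm:waves}, fix $\cW$ realizing $z_0=(\lambda b,\omega)$ with bound $\epsilon/2$. For large $R$ put
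\[
t=R^{-q_*},\qquad s=\lambda/R,\qquad y=\chi\,(u_s-u)^R+(1-\chi)\,t^2v_\omega,\qquad U=u^R+y.
\]
Then $e=\Phi(U)$ vanishes for $r\le1$, and $\|U\|_q\le CR^{-q}$ and $\|y\|_{n-1}\le CR^{-1-q}$ on $\{r>1/2\}$. The function $Ly$ vanishes for $r\ge2$, and by \eqref{eq:quad},
\[
\|e-Ly\|'_{n-1+q}\le CR^{-1-2q}=o(t^2).
\]
Here we used $2q>n-2$. It follows that $\|e\|'_{n-1+q}\le CR^{-1-q}=o(t)$ and $\|U\|_0\|e\|'_{n-1+q}=o(t^2)$. By the divergence theorem, \eqref{eq:flux}, and \eqref{eq:scale},
\[
\langle e,\cdot\rangle=t^2Q_2(v_\omega)-Q_1\big((u_s-u)^R\big)+o(t^2)=t^2(\lambda b,\omega)+o(t^2).
\]

So Proposition \ref{prop:glue} applies in case (b). Define smooth vacuum data on $M$ by $\bar u=u_s$ inside the sphere $r=R$, and $\bar u^R=U+tv+v'$ for $r>1/2$. Near infinity $\bar u-u-v_\omega\in\cX_{n-1+q}$. Hence $\bar u-u\in\cX_{n-1}$ and $Q_\infty(\bar u-u)=(0,\omega)$, as required.

The region inside $r=R$ contributes at most $CsR^{q_*-q}=o(1)$ to $\|\bar u-u\|_*$. By scaling, the remaining region contributes at most
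\[
t^{-1}\|y+tv+v'\|_*\le\epsilon/2+o(1).
\]
This proves \eqref{eq:small} for large $R$. If the end is not stationary, we may take $u_s=u$ on $M_0$, and then $\bar u=u$ there.

Finally, suppose that $u\in\cX_{q_*}$ and that \eqref{eq:small} holds with a weight $\beta>q_*$. By \eqref{eq:quad}, $\|L(\bar u-u)\|'_{\beta+q_*}\le C\epsilon$ outside a fixed sphere. Since $\beta+q_*>n-1$, the divergence theorem gives $|Q_\infty(\bar u-u)|\le C\epsilon$. For $\omega\neq0$ this is impossible when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}\textup{(ii)}]
Let $u_1,u_2$ be vacuum ends in a bounded set of $\cX_q$, possibly depending on $R$. Suppose that
\[
\PP(u_2)-\PP(u_1)=s\,(b+o(1))\quad\text{as }R\to\infty,
\]
where $b$ is future timelike, $0<s\le1$, and $sR^{2q+2-n}\to\infty$. Put $t^2=sR^{2-n}$ and $U=\chi u_1^R+(1-\chi)u_2^R$. Then $e=\Phi(U)$ is supported in $\overline A$, and $\|U\|_0+\|e\|'_0\le CR^{-q}=o(t)$. By \eqref{eq:flux} and \eqref{eq:scale},
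\[
\langle e,\cdot\rangle=Q_2(u_2^R-u_1^R)+O(R^{-2q})=t^2(b,0)+o(t^2).
\]
Theorem \ref{thm:waves}(i) and case (c) of Proposition \ref{prop:glue} give, for large $R$, vacuum data $\bar u$ equal to $u_1$ for $r\le R$ and to $u_2$ for $r\ge4R$. With $s=1$, this attaches any end for which the increase of $\PP$ is future timelike, as in \cite{MOT} for $n=3$.

Now let $u_s$ be the family of Proposition \ref{prop:lower} with $u_s=u$ on $M_0$, and let $u'=(g'-\delta,\pi')$. If $\PP(u')=\PP(u)$, take $u_1=u_s$, $u_2=u'$, and $s=R^{n-2-2q}\log R$. Then for $\beta<q$,
\[
\|\bar u-u\|_\beta\le C\big(s+R^{\beta-q}\sqrt{\log R}\big)\to0.
\]

In general, fix a small $s>0$. The mass $m_s$ of $u_s$ is less than $m$, so we can choose a Schwarzschild spacetime with mass in $(m_s,m')$. In isotropic coordinates, its slices $x\mapsto\Lambda(0,x)$, with $\Lambda$ in the identity component of the Lorentz group, have energy-momenta in all future timelike directions. Choose a smooth path $\Lambda(\tau)$, constant for $\tau\le1$ and for $\tau\ge2$, whose first slice has the direction of $\PP(u_s)$ and whose last has that of $\PP(u')$. Attach the first slice to $u_s$. Then replace it by $x\mapsto\Lambda(\delta_0\log r)(0,x)$. For small $\delta_0>0$ this immersion is spacelike, and it is unchanged up to an arbitrarily large radius. Finally attach $u'$. In both gluings the increase of $\PP$ is future timelike.
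\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}
Let $\xi=(N,X)$ solve $D\Phi_u^*\xi=0$ and tend to $a\ne0$. We use the following result of Beig--Chru\'sciel \cite{BC} and Chru\'sciel--Maerten \cite[Propositions 2.1 and 2.2]{CM}. For vacuum data decaying as in Theorem \ref{thm:rigid}, we have $\xi-a=O(r^{-q})$ with all derivatives. Moreover, $E=0$ if $a^0=0$, and otherwise the energy-momentum vector is proportional to $a$. Since $E>|\bP|$, we can normalize $a$ to be the future unit timelike vector dual to $\PP(u)$. In our conventions $a=(E,-\bP)/m$.

The stationary development is the vacuum metric
\[
\bg=-N^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt),
\]
defined for large $r$. In the coordinates $(0,x)+ta\in\R^{1+n}$, it is invariant under translation by $a$. It differs from the Minkowski metric by $O(r^{-q})$ with all derivatives, where $r$ is comparable to the distance from the axis $\R a$. We identify $\fp$ with the Killing fields of Minkowski space, and $\fl$ with the Lorentz algebra.

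We will use the following standard observation twice.

\begin{lemma}\label{lem:cov}
Let $\bh$ be an $a$-invariant symmetric tensor on Minkowski space, defined for large $r$, with linearized Einstein tensor ${\bf G}$. Let $Y\in\fp$, and suppose that ${\bf G}(Y,\cdot)=O(r^{-s})$ in the mean over dyadic shells, with $s>n$. If $v$ denotes the linearized data of $\bh$ on a spacelike hyperplane, then $Q_\infty(v;Y)$ does not depend on the hyperplane.
\end{lemma}
\begin{proof}
Cut off $\bh$ near the axis, preserving its invariance. If $\nu$ is the unit normal of the hyperplane, then $Y\cdot Lv=2{\bf G}(Y,\nu)$. So $Q_\infty(v;Y)$ is twice the flux of the divergence-free field ${\bf G}(Y,\cdot)$ through the hyperplane. Between two hyperplanes, the flux through $\{r=\rho\}$ is $O(\rho^{n-s})$ along a sequence $\rho\to\infty$.
\end{proof}

Until the end of the proof of part (i), we rescale by $R$ without changing notation, and put $\epsilon=R^{-q}$. Thus $\bg$ differs from the Minkowski metric by $O(\epsilon r^{-q})$, the difference $\bar u-u\in\oX_q$ vanishes on the unit ball $\BB$, and $\|\bar u-u\|_q\le C\epsilon$. The Lorentzian length of $\PP(u)$ is now $\mu=c_nmR^{2-n}$, so
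\begin{equation}\label{eq:mu}
\epsilon^2=o(\mu)\quad\text{as }R\to\infty.
\end{equation}
The positive constants $c$ and $C$ do not depend on $R$ or $\bar u$.

We will compare $\bar u$ with a suitably chosen slice of $\bg$. Let $\cZ$ be the space of maps
\[
Z=(Z^0,\vec Z)=Z'+(1-\chi)\zeta:\R^n\to\R^{1+n},
\]
where $\zeta\in\fl$ and $Z'=0$ on $\BB$, with norm $|\zeta|+\sup_\rho\rho^q\|(\partial Z')(\rho\,\cdot)\|_{W^{k,p}(A)}$. For small $Z$, let $u_Z$ be the vacuum data induced from $\bg$ on $\{r>1/2\}$ by
\[
F_Z(x)=\exp\big((1-\chi(x))\zeta\big)\big((0,x)+Z'(x)\big).
\]
The metric involves one derivative of $F_Z$, and the second fundamental form involves two. Since $\Lambda=\exp\zeta$ is a Minkowski isometry and all derivatives of $\bg$ decay, the map $Z\mapsto u_Z-u$ is $C^1$ from a fixed ball of $\cZ$ to $\oX_q$. Its derivative is $\cK+O(\epsilon+\|Z\|)$, where
\[
\cK Z=\big(\Lie_{\vec Z}\delta,\ \partial^2Z^0-(\Delta Z^0)\delta\big).
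\]
We have $L\cK=0$ and $\ker\cK=\fp$ on $\R^n$.

There is a constant vector $Z_\infty$ with $Z'=Z_\infty+O(r^{1-q})$. Near infinity, and modulo $\cX_{2q}$, $u_Z$ is the sum of $\cK Z'$ and the linearized data of $\bg$ on the hyperplane $\Lambda((0,x)+Z_\infty)$. The first summand has no flux. The linearized Einstein tensor of $\bg$ is $O(r^{-2-2q})$, so Lemma \ref{lem:cov} gives
\begin{equation}\label{eq:lorentz}
\PP(u_Z)=\PP(u)\circ\Lambda.
\end{equation}

Let $\|v\|_\cH=\|\bD v\|_{L^2(\R^n)}$. This is finite on $\oX_q$, and it controls $\|h/r\|_{L^2}$ by Hardy's inequality. By \eqref{eq:structure}, $\cB(\cdot\,;a)$ extends to a quadratic form bounded in this norm. Explicitly,
\begin{align*}
\cB(v;a)=\int\Big[a^0\Big(&\tfrac14|\partial h|^2-\tfrac14|\partial\tr h|^2-\tfrac12|\Div h|^2+\tfrac12\Div h\cdot\partial\tr h\\
&+|w|^2-\tfrac1{n-1}(\tr w)^2\Big)+a^i\,w\cdot\partial_ih\Big]dx.
\end{align*}

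\begin{lemma}\label{lem:gauge}
There is a bounded linear map $\cG:\oX_q\to\cZ$ with $\cG\cK=I$ such that
\[
\cB(v;a)\ge c\|v\|_\cH^2-C\|Lv\|_{\dot H^{-1}}^2\qquad\text{whenever }\cG v=0.
\]
\end{lemma}
\begin{proof}
Given $v=(h,w)$, solve on $\R^n$
\[
(1-n)\Delta Z_v^0=\tr w,\qquad\Delta\vec Z_v=\Div h-\tfrac12\partial\tr h,\qquad\partial Z_v=O(r^{-q}).
\]
Since $0<q<n-2$, the Newtonian potential applied to the differentiated equations gives a solution, with $\partial Z_v$ bounded in the norm above. It is unique up to constants. Let $\Pi$ be the $L^2(\BB)$ projection onto $\fp$. Let $\mathcal E$ be restriction to $\BB$ followed by an extension operator with support in $2\BB$, bounded on $W^{k+1,p}$ and on $H^2$. Define
\[
\cG v=(I-\mathcal E)(I-\Pi)Z_v\in\cZ.
\]
If $v=\cK Z$ with $Z=Z'+(1-\chi)\zeta$, then $Z_v=Z-\zeta$ up to a constant. As $Z$ vanishes on $\BB$, we get $(I-\Pi)Z_v=Z$ and $\cG v=Z$.

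Put $v_1=(h_1,w_1)=v-\cK Z_v$. Then $\tr w_1=0$ and $\Div h_1=\frac12\partial\tr h_1$, so that
\[
Lv=Lv_1=(-\tfrac12\Delta\tr h_1,\ 2\Div w_1).
\]
By the Fourier transform, $v_1=(\sigma,\tau)+v_2$, with $\sigma,\tau$ transverse-traceless and $\|v_2\|_\cH\le C\|Lv\|_{\dot H^{-1}}$. Integration by parts in the formula for $\cB$ gives
\begin{equation}\label{eq:TT}
\cB(v-v_2;a)=\cB\big((\sigma,\tau);a\big)\ge(a^0-|\vec a|)\int\big(\tfrac14|\partial\sigma|^2+|\tau|^2\big)dx.
\end{equation}

Now let $\cG v=0$, so that $\cK Z_v=\cK\mathcal E(I-\Pi)Z_v$. The second derivatives of $Z_v$ are linear combinations of the components of $\bD\cK Z_v$, and $\cK Z_v=-v_1$ on $\BB$. The inequalities of Poincar\'e and Hardy therefore give
\[
\|\cK Z_v\|_\cH\le C\|(I-\Pi)Z_v\|_{H^2(\BB)}\le C\|v_1\|_{H^1(\BB)\times L^2(\BB)}\le C\|v_1\|_\cH.
\]
Hence $\|v\|_\cH\le C\|(\sigma,\tau)\|_\cH+C\|Lv\|_{\dot H^{-1}}$. Together with \eqref{eq:TT} and the boundedness of $\cB$, this proves the lemma.
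\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}\textup{(i)}]
The map $Z\mapsto\cG(u_Z-u)$ has derivative $I+O(\epsilon+\|Z\|)$. For large $R$, the inverse function theorem gives $Z$ with $\|Z\|\le C\epsilon$ such that
\[
v=(h,w)=\bar u-u_Z\quad\text{satisfies}\quad\cG v=0,\quad\|v\|_q\le C\epsilon.
\]
Put $e=\Phi(\bar u)$, $b=\PP(\bar u)-\PP(u_Z)$, and $\mathcal D=\|v\|_\cH^2+\|e\|_{L^1}$. By \eqref{eq:structure},
\begin{equation}\label{eq:diff}
e=Lv+\partial G_1+G_2,\qquad|G_1|+r|G_2|\le C\epsilon r^{-q}\big(|\bD v|+|h|/r\big).
\end{equation}
Since $\|e\|'_q\le C\epsilon$, we have $\|e\|_{\dot H^{-1}}^2\le\|\Delta^{-1}e\|_{L^\infty}\|e\|_{L^1}\le C\epsilon\|e\|_{L^1}$. With Hardy's inequality this gives
\begin{equation}\label{eq:Lv}
\|Lv\|_{\dot H^{-1}}^2\le C\epsilon\mathcal D.
\end{equation}

Let $\xi_Z$ be the lapse and shift of the Killing field $a$ along $F_Z$. It satisfies $D\Phi_{u_Z}^*\xi_Z=0$, as one sees by approximating $F_Z$ locally by smooth embeddings. With $a_Z=\Lambda^{-1}a=a+O(\epsilon)$, we have $|\xi_Z-a_Z|+r|\partial\xi_Z|\le C\epsilon r^{-q}$. Integration by parts gives
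\[
\lim_{\rho\to\infty}\int_{r\le\rho}\xi_Z\cdot D\Phi_{u_Z}v\,dx=b(a_Z).
\]
By \eqref{eq:structure} again, $e-D\Phi_{u_Z}v=\cA'(0)(\bD v,\bD v)+\partial G_3+G_4$, where
\[
\epsilon r^{-1}|G_3|+|G_4|\le C\epsilon\big(|\bD v|+|h|/r\big)^2.
\]
We pair this with $\xi_Z$ and integrate the term $\partial G_3$ by parts. It has no flux at infinity, so
\[
b(a_Z)=\int\xi_Z\cdot e\,dx+\cB(v;a)+O(\epsilon)\|v\|_\cH^2.
\]
The dominant energy condition gives $\xi_Z\cdot e\ge c|e|$. By Lemma \ref{lem:gauge} and \eqref{eq:Lv}, for large $R$,
\begin{equation}\label{eq:energy}
b(a_Z)\ge c\mathcal D.
\end{equation}

It remains to pass from the energy to the mass. By \eqref{eq:diff}, $b=\int e-\int G_2$, and $|\int G_2|\le C\epsilon\|v\|_\cH$ because $r^{-1-q}$ is square integrable on $\{r\ge1\}$. Also $e_0\ge(1-C\epsilon r^{-q})|(e_i)|$. Hence $b=b'+b''$, where $b'$ is in the closed future cone and
\[
|b'|\le C\|e\|_{L^1},\qquad|b''|\le C\epsilon\Big(\|v\|_\cH+\int r^{-q}|e|\,dx\Big).
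\]
Both terms in the parentheses are $O(\epsilon)$, and the second is at most $\|e\|_{L^1}$. Thus $|b''|\le C\epsilon^2$ and $|b''|^2\le C\epsilon^2\mathcal D$, and so
\[
b_0^2-|\vec b|^2\ge-2|b'||b''|-|b''|^2\ge-C\epsilon^2\mathcal D.
\]
By \eqref{eq:lorentz}, $\PP(u_Z)$ is $\mu$ times the dual of $a_Z$. Using \eqref{eq:energy} and \eqref{eq:mu}, the squared Lorentzian length of $\PP(\bar u)$ is
\[
\mu^2+2\mu\,b(a_Z)+b_0^2-|\vec b|^2\ge\mu^2+(2c\mu-C\epsilon^2)\mathcal D\ge\mu^2+c\mu\mathcal D.
\]
As $\PP(\bar u)(a_Z)>0$, the energy-momentum of $\bar u$ is future timelike, and $\overline m\ge m$. Equality forces $\mathcal D=0$, that is, $\bar u=u_Z$.
\end{proof}

We now undo the scaling. For part (ii) we read off the intrinsic angular momentum from an invariant of $(\bg,a)$. In Lorentz coordinates with $a=\partial_t$, write
\[
\bg=-V^2(dt+\theta)^2+\gamma,\qquad\Theta=d\theta=d\big(a^\flat/\bg(a,a)\big),
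\]
where $V$, $\theta$, and $\gamma$ are defined on the hyperplane $a^\perp$. For $n=3$, the next lemma is a weak form of the expansion of Beig and Simon \cite{BS}.

\begin{lemma}\label{lem:twist}
We have $\Theta=\Theta_0+o(r^{-n})$, where the components of $\Theta_0$ are smooth and homogeneous of degree $-n$.
\end{lemma}
\begin{proof}
Extend $V$, $\theta$, and $\gamma$ smoothly to $\R^n$. The mixed components of the vacuum equations say that $j^l=\partial_i(\sqrt{\det\gamma}\,V^3\Theta^{il})$ vanishes for large $r$. Since $j$ is divergence-free, $j^l=\partial_i(x^lj^i)$. Hence $\partial_i\Theta_{il}=\partial_iH_{il}$, where
\[
H_{il}=\Theta_{il}-\sqrt{\det\gamma}\,V^3\Theta^{il}+x^lj^i.
\]
As $\Theta$ is closed and decays, $\Theta_{jl}=\Delta^{-1}(\partial_j\partial_iH_{il}-\partial_l\partial_iH_{ij})$.

If $\Theta=O(r^{-s})$ with all derivatives, then $H=O(r^{-s-q})$ with all derivatives. The operator $\partial^2\Delta^{-1}$ preserves such decay at any rate in $(0,n)$. Starting from $s=1+q$, after finitely many steps we find that $H$ decays at a rate greater than $n$. Then $\partial^2\Delta^{-1}H=(\partial^2\Gamma)\int H+o(r^{-n})$, where $\Gamma$ is the fundamental solution of $\Delta$.
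\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}\textup{(ii)}]
Since $\PP(\bar u)=\PP(u)$, we are in the equality case of (i). Thus $\bar u$ is induced by an embedding $F$ with $dF\to\Lambda$ at infinity and $|\Lambda-I|\le CR^{-q}$. By \eqref{eq:lorentz}, $\Lambda a=a$. The lapse and shift $\bar\xi$ of $a$ along $F$ therefore tend to $a$. The stationary development of $(\bar u,\bar\xi)$ is $\bar\bg=\Psi^*\bg$, where $\Psi((0,x)+ta)=F(x)+ta$. Hence $\overline\Theta=\Psi^*\Theta=\Lambda^*\Theta_0+o(r^{-n})$, and
\begin{equation}\label{eq:twistdiff}
\limsup_{r\to\infty}r^n|\overline\Theta-\Theta|\le CR^{-q}.
\end{equation}

In the rest of the proof, decay is measured in $W^{2,p}$ on rescaled shells, and in $L^p$ for second derivatives. Subtract the equations \eqref{eq:prolong} for $\bar\xi$ and $\xi$. If $\bar\xi-\xi=O(r^{-s})$, we find $\partial^2(\bar\xi-\xi)=O(r^{-2-s'})$ with $s'=\min(s+q,n-1)$. Integration from infinity gives $\bar\xi-\xi=O(r^{-s'})$. Starting from $s=q$, we reach $\bar\xi-\xi=O(r^{1-n})$. So $\bh=\bar\bg-\bg=O(r^{1-n})$. Both metrics are vacuum, so the linearized Einstein tensor of $\bh$ is $O(r^{-n-1-q})$.

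Let $Y\in\fl$ fix $a$. The pair $\bar u-u$ agrees with the linearized data of $\bh$ up to terms which have no flux at infinity. By Lemma \ref{lem:cov}, we may compute $Q_\infty(\bar u-u;Y)$ on $a^\perp$, where $Y$ is a rotation. With $\vartheta_i=\bh(a,\partial_i)$, the result is the limit of $Q_\rho((0,w_\vartheta);Y)$, where
\[
w_\vartheta=-\tfrac12\Lie_\vartheta\delta+(\Div\vartheta)\delta.
\]
If $\vartheta=d\varphi$, then $(0,w_\vartheta)=\cK(-\varphi,0)$, which has no flux. On the simply connected shell $\rho A$, we can subtract an exact form from $\vartheta$ to arrange that $\|\partial\vartheta\|_{L^2}\le C\|d\vartheta\|_{L^2}$. Averaging over the spheres in this shell gives
\[
|Q_\infty(\bar u-u;Y)|\le C|Y|\limsup_{r\to\infty}r^n|d\vartheta|.
\]
Finally, $\theta_i=\bg(a,\partial_i)/\bg(a,a)$, so $|d\vartheta+\overline\Theta-\Theta|=O(r^{-n-q})$. The conclusion follows from \eqref{eq:twistdiff}.
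\end{proof}

\begin{cor}
Let $(M,g,\pi)$ be asymptotically flat vacuum data with $E>|\bP|$, all of whose derivatives decay as in Theorem \ref{thm:rigid}. The following are equivalent.
\begin{enumerate}
\item[(i)] For all $\alpha$, $\vec\gamma$, $\epsilon$ and every compact set $M_0$, the data in Theorem \ref{thm:critical} can be chosen equal to $(g,\pi)$ on $M_0$.
\item[(ii)] The end is not stationary.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{thm:local} shows that (ii) implies (i). If the end is stationary, choose $(\alpha,\vec\gamma)$ which changes the intrinsic angular momentum, and take $\epsilon=1$. Since $\|\cdot\|_q\le C\|\cdot\|_*$, Theorem \ref{thm:rigid}(ii) rules out such a perturbation when $M_0$ is large.
\end{proof}

\end{document}
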